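# Poisson statistics for the Anderson model with an arbitrary bounded single-site distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model on $\mathbb Z^d$, $d\ge1$, with any bounded nonconstant i.i.d. potential. Throughout the localization region we prove that the eigenvalues are simple, and that the unfolded eigenvalues converge to a Poisson process at almost every energy with respect to the density of states. The region always contains a neighbourhood of both ends of the spectrum. This gives Poisson statistics for the Anderson–Bernoulli model in every dimension and at every coupling. The main step is a single argument that yields both a Wegner estimate and a level-spacing estimate, with stretched-exponential probability and with no regularity assumption on the distribution.

## 1. Introduction

Let $\mu$ be a compactly supported probability measure on $\mathbb R$ that is not a point mass. Let $(V_x)$ be i.i.d. with law $\mu$, and set
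$$(Hu)(x)=-\sum_{y\sim x}u(y)+V_xu(x)\qquad\text{on }\ell^2(\mathbb Z^d).$$
Let $H_L$ be the same operator on the torus $T_L=(\mathbb Z/L\mathbb Z)^d$. Distances are in the sup metric, $B_r(x)$ is the closed ball, and eigenvalues are counted with multiplicity.

The integrated density of states $N$ is defined by $\int f\,dN=\mathbb E f(H)(0,0)$. We use the following standard facts [CS, Ki]. The function $N$ is continuous. The measure $dN$ is the weak limit of the normalized expected eigenvalue counting measures of $H_L$. Its support is the almost sure spectrum $\Sigma=\operatorname{supp}\mu+[-2d,2d]$.

Localization is expected to imply Poisson statistics whatever the law $\mu$. We prove this on the following set of energies.

**Definition.** The torus $T_L$ is *good at $E$* if $G=(H_L-E)^{-1}$ exists, $\|G\|\le e^{L/2}$, and $|G(0,y)|\le L^{-2d}$ for $|y|\ge L/4$. With $p=42d^2$, the *localization region* is
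$$\Xi=\Big\{E:\ \liminf_{L\to\infty}L^{p}\,\mathbb P(T_L\text{ is not good at }E)=0\Big\}.$$

This condition is a weak form of the usual output of multiscale analysis or of the fractional moment method.

### Results

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H_L$, with orthonormal eigenvectors $\psi_i$. Define a random measure on $(\mathbb R/\mathbb Z)^d\times\mathbb R$ by
$$\xi_{L,\tau}=\sum_i\sum_{x\in T_L}|\psi_i(x)|^2\,\delta_{(x/L,\;L^d(N(\lambda_i)-\tau))}.$$
Its second marginal is the point process of unfolded eigenvalues.

**Theorem 1 (Poisson statistics).**

(a) For $dN$-almost every $E\in\Xi$, the measure $\xi_{L,N(E)}$ converges in distribution, as $L\to\infty$, to the Poisson process with Lebesgue intensity. In particular, $\sum_i\delta_{L^d(N(\lambda_i)-N(E))}$ converges to the Poisson process of rate one.

(b) For Lebesgue-almost every $E\in\Xi$ with $N'(E)>0$, the process $\sum_i\delta_{L^d(\lambda_i-E)}$ converges to the Poisson process of rate $N'(E)$.

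(c) For every $J=[E_1,E_2]\subset\Xi$ and every $s>0$, in probability,
$$L^{-d}\,\#\{i:\lambda_i,\lambda_{i+1}\in J,\ L^d(N(\lambda_{i+1})-N(\lambda_i))>s\}\longrightarrow (N(E_2)-N(E_1))\,e^{-s}.$$

**Theorem 2 (Wegner estimate, level spacing, simplicity).** There is $\zeta=\zeta(d)>0$ with the following property. Let $J\subset\Xi$ be a compact interval, let $\delta>0$ be small enough depending on $d,\mu,J$, and let $L\ge|\log\delta|^2$.

(a) For $E\in J$,
$$\mathbb E\operatorname{tr}\mathbf 1_{[E-\delta,E+\delta]}(H_L)\le L^de^{-|\log\delta|^\zeta},\qquad N(E+\delta)-N(E-\delta)\le e^{-|\log\delta|^\zeta}.$$

(b) The probability that $H_L$ has two eigenvalues in $J$ at distance at most $\delta$ is at most $L^{2d}e^{-|\log\delta|^\zeta}$.

(c) Almost surely the spectrum of $H$ in $\Xi$ is pure point and simple, and the eigenfunctions are $O(e^{-|x|^\beta})$ for every $\beta<1$.

**Theorem 3 (where these results apply).** The set $\Xi$ is open.

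(a) For every $\mu$ and $d$, it contains $\min\Sigma$ and $\max\Sigma$. In particular, it has positive $dN$-measure.

(b) There is $c_d>0$ such that, if every atom of $\mu$ has mass at most $c_d$, then $\Xi=\mathbb R$ for the potential $\kappa V$ whenever $\kappa$ is large enough.

Theorems 1 and 2 therefore hold unconditionally near the ends of the spectrum of the Anderson–Bernoulli model. They also hold on the whole spectrum at large disorder for every atomless $\mu$, however singular.

### Previous results

*Regular laws.* Poisson statistics were first proved by Molchanov [Mo] for a one-dimensional model, and by Minami [Mi] on $\mathbb Z^d$ for $\mu$ with a bounded density. Joint limits in space and energy, and unfolded statistics, were developed in [KN, GK]. Simplicity for regular laws is due to Simon [Si]. Klein and Molchanov [KM] derived it from Minami's two-eigenvalue estimate.

Combes, Germinet and Klein [CGK], whose paper is our starting point, extended Minami's estimate to atomless $\mu$ by spectral averaging. Their bound is expressed through the concentration function of $\mu$, which does not tend to zero when there are atoms. See [DK] for Hölder continuous laws, and [CGK, DE] for continuum models with a density.

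*Laws with atoms, $d=1$.* Bourgain [B] proved Poisson statistics for certain small algebraic Bernoulli couplings. Han [H] recently proved them for every bounded nonconstant potential, at every energy in the interior of the spectrum. Both proofs use transfer matrices.

*Laws with atoms, $d\ge2$.* Following the continuum work of Bourgain and Kenig [BK], localization near the edge was proved by Ding and Smart [DS] for $d=2$, by Li and Zhang [LZ] for $d=3$, and by Li, Liu and Zhang [LLZ] for all $d\ge2$. These proofs combine unique continuation with Sperner's lemma and give polynomial probability bounds.

For the uniform law on a large number of equally spaced values, at large disorder, Imbrie [I] proved localization together with versions of Theorem 2(a),(b). His bounds have a large fixed power of $1/|\log\delta|$ in place of $e^{-|\log\delta|^\zeta}$.

*What is new.* To my knowledge, for $d\ge2$ Poisson statistics were not known for any law with atoms, and simplicity was not known for the Bernoulli law. The bounds in Theorem 2 improve on every power of $1/|\log\delta|$. The proof does not use the localization results just cited. We treat only lattice models with periodic boundary conditions, and Theorem 1(a) is an almost-everywhere statement. For $d=1$, Han's every-energy result is stronger in that respect.

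### The idea

Suppose all obstructions to decay lie in a small set $D$. Surround $D$ by many shells of equal width, and reveal the potential one shell at a time.

If a cluster of eigenfunctions has size $a$ on the unrevealed region, that region can move their eigenvalues by about $a^2$. Changing one suitable site of the next shell produces a rank-one perturbation of the cluster of that same size, while all later shells have a much smaller effect. A nonzero rank-one matrix is neither zero nor, in dimension at least two, a multiple of the identity. So each shell has a definite chance of destroying a resonance with a given energy, or a near-degeneracy.

The use of one influential site per annulus comes from Imbrie [I]; see also the martingale argument for a hierarchical model in [LSZ]. In [I] the energy windows are prescribed in advance and the radii grow geometrically, which leaves logarithmically many trials. Here the window is set by the actual size $a$ of the tail. This gives a power of $L$ many trials, and a very crude lower bound on $a$ suffices.

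## 2. Preliminaries

### 2.1 Reduction to two values

We use the Bernoulli decomposition of [AGKW]. Choose $c$ that is not an atom of $\mu$ and has $\varpi:=\mu((-\infty,c))\in(0,1)$. Fix $0<q\le\min(\varpi,1-\varpi)$. Choose $\gamma>0$ with
$$\mu((-\infty,c-\gamma])>\varpi/2,\qquad \mu([c+\gamma,\infty))>(1-\varpi)/2.$$

Let $F^{-1}$ be the quantile function of $\mu$, and let $U_x$ be i.i.d. uniform on $(0,1)$. We realize $V_x$ as $F^{-1}(\varpi U_x)$ with probability $\varpi$, and as $F^{-1}(\varpi+(1-\varpi)U_x)$ otherwise. The first value is at most $c$, and at most $c-\gamma$ if $U_x\le1/2$. The second is at least $c$, and at least $c+\gamma$ if $U_x\ge1/2$.

Thus, conditionally on $(U_x)$, the $V_x$ are independent, and each takes two values at distance at least $\gamma$, each with probability at least $q$. Set
$$b=\max_{v\in\operatorname{supp}\mu}|v|,\qquad \Gamma=\max(4,\sqrt b,1/\gamma).$$

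### 2.2 Regular sites

We work on $\mathbb Z^d$ or on a torus of side at least $2r+1$. A site $x$ is *$(r,E)$-regular* if every $u:B_r(x)\to\mathbb C$ satisfies
$$|u(x)|\le\Gamma^r\max_{B_{r-1}(x)}|(H-E)u|+\Gamma^{-1}\max_{B_r(x)}|u|.\tag{2.1}$$
Otherwise it is *singular*. This property depends only on the potential in $B_r(x)$. The probability $\pi(r,E)$ that a site is singular is the same on $\mathbb Z^d$ and on these tori, and it is nonincreasing in $r$.

If $z\in\mathbb C$ and $|z-E|\le\Gamma^{-r-1}$, then (2.1) holds with $z$ in place of $E$ and $2\Gamma^{-1}\le\Gamma^{-1/2}$ in place of $\Gamma^{-1}$. If all sites of $B_{tr}(x)$ are $(r,E)$-regular, we can iterate this $t$ times and obtain
$$|u(x)|\le2\Gamma^r\max_{B_{tr}(x)}|(H-z)u|+\Gamma^{-t/2}\max_{B_{tr}(x)}|u|.\tag{2.2}$$

Green's function bounds imply regularity. Let $L\ge8$, $R=\lfloor(L-1)/2\rfloor$ and $G=(H_L-E)^{-1}$. The function $(H_L-E)(\mathbf 1_{B_{R-1}(0)}u)$ differs from $\mathbf 1_{B_{R-1}(0)}(H-E)u$ only where $|y|\in\{R-1,R\}$, and there by at most $2d\max_{B_R(0)}|u|$. Applying $G$ gives
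$$|u(0)|\le L^d\|G\|\max_{B_{R-1}(0)}|(H-E)u|+2dL^d\max_{|y|\ge L/4}|G(0,y)|\,\max_{B_R(0)}|u|.\tag{2.3}$$

### 2.3 Scales

Let $\alpha=40d$. A pair of integers $(r,L)$ is *admissible* if $r\ge r_0$ and $r^\alpha\le L\le r^{\alpha+1}$. Here $r_0$ is a large constant that depends only on $d$ and $q$, and in particular not on $\Gamma$. For an admissible pair we write
$$n=r^{d+3},\qquad M=\Gamma^{2r},\qquad \varepsilon_L=\Gamma^{-\sqrt L}.$$

**Lemma 2.1.** Let $(r,L)$ be admissible, and let $H$ act on $\mathbb Z^d$ or on a torus of side at least $L$. Suppose that at most $n$ sites of $B_{L/4}(x)$ are $(r,E)$-singular. Let $|z-E|\le1/M$, and suppose that $G=(H-z)^{-1}$ has norm at most $\Gamma^{\sqrt L}$. Then there is $u$ supported in $B_{L/5}(x)$ with
$$u(x)=G(x,x),\qquad\|(H-z)u-\mathbf 1_x\|\le\Gamma^{-2L^{3/4}}.$$
Consequently $|G(x,y)|\le\Gamma^{-L^{3/4}}$ for $|y-x|\ge L/4$.

*Proof.* Let $g=G\mathbf 1_x$. Some subinterval of $[1,L/5]$ of length $L/(10n)$ contains no distance from $x$ to a singular site. Let $\rho$ be an integer nearest to its midpoint.

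For $|y-x|\in\{\rho,\rho+1\}$, apply (2.2) at $y$ with $t=\lfloor L/(30nr)\rfloor$. This gives $|g(y)|\le\Gamma^{\sqrt L-t/2}$. Put $u=\mathbf 1_{B_\rho(x)}g$. Then $(H-z)u-\mathbf 1_x$ is supported on those two spheres and is bounded by $2d\,\Gamma^{\sqrt L-t/2}$. Since $nr\le L^{1/8}$, the first claim follows.

The second follows from $\|g-u\|\le\|G\|\,\Gamma^{-2L^{3/4}}$ and the symmetry of the matrix $G$. ∎

## 3. The main estimate

**Proposition 3.1.** Let $(r,L)$ be admissible, let $E_0\in\mathbb R$, and let $D\subset T_L$ be a deterministic set with $1\le|D|\le n$. Consider the following two conditions.

- (I) $\operatorname{dist}(E_0,\sigma(H_L))\le\varepsilon_L$.
- (II) $H_L$ has two eigenvalues at distance at most $\varepsilon_L$, one of them within $1/M$ of $E_0$.

For each of them, the probability that it holds and that all sites outside $D$ are $(r,E_0)$-regular is at most $\exp(-r^{5/2})$.

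Fix one of the two conditions, and condition on $(U_x)$. Let $\mathcal B$ be the finite set of potentials in the event to be estimated. We only ever compare elements of $\mathcal B$ with each other, so we never need regularity to survive a change of the potential.

In this section $H=H_L$, and
$$w=r^3,\qquad h=r^{3d+3},\qquad\theta=\Gamma^{-r^2/2},$$
$$A_j=\{x:\operatorname{dist}(x,D)>jw\},\qquad |u|_j=\max_{A_j}|u|.$$

We write $X\lesssim Y$ for $X\le\Gamma^{Cr}Y$ with $C=C(d)$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Since $L^d,M,b\lesssim1$, sums over sites or eigenvectors can be bounded by their largest terms. On the other hand, $\theta\,\Gamma^{Cr}$ is as small as we like once $r_0$ is large.

By (2.2) with $t=r^2$, for $V\in\mathcal B$, $j\ge1$, $x\in A_j$ and $|\lambda-E_0|\le2/M$ we have
$$|u(x)|\le2\Gamma^r\max_{B_w(x)}|(H-\lambda)u|+\theta|u|_{j-1}.\tag{3.1}$$

### 3.1 A cluster that stays isolated over many shells

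**Lemma 3.2.** To each $V\in\mathcal B$ one can assign a real number $E$, an ordered real orthonormal eigenbasis $(\psi_i,\lambda_i)$, an integer $1\le k\le n$, and $j_0\in\{0,h,\dots,(n-1)h\}$, with the following properties.

In case (I), $E=E_0$. In case (II), $k\ge2$. In both cases $|\lambda_i-E_0|\le2/M$ for $i\le k$. Finally, for every $j_0<j<j_0+h$, the number $a=\max_{i\le k}|\psi_i|_j$ satisfies $0<a\le\theta$, and
$$|\psi_i|_{j+1}\le\theta a,\qquad|\lambda_i-E|\le\theta^2a^2\qquad(i\le k),\tag{3.2}$$
$$|\lambda_i-E|\ge M^{-1}\max\big(\theta^{-2}a^2,\ |\psi_i|_{j-1}^2\big)\qquad(i>k).\tag{3.3}$$

*Proof.* In case (I) put $E=E_0$ and $k_0=1$. In case (II) let $E$ be an eigenvalue of the pair that lies within $1/M$ of $E_0$, and put $k_0=2$. Order the eigenvalues so that $\eta_i=|\lambda_i-E|$ is nondecreasing. Then $\eta_{k_0}\le\varepsilon_L$. Let $m\ge k_0$ be the number of $i$ with $\eta_i\le1/M$.

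*Step 1: $m\le n$.* Otherwise some nonzero $u\in\operatorname{span}(\psi_1,\dots,\psi_m)$ vanishes on $D$. At a maximum point of $|u|$, (2.1) gives
$$\|u\|_\infty\le(2\Gamma^{-r}L^{d/2}+\Gamma^{-1})\|u\|_\infty,$$
which is impossible.

*Step 2: every normalized eigenvector $\psi$ satisfies $|\psi|_{nh}^2\ge\varepsilon_L$.* This is the familiar cone argument; compare [CS, I, LZ]. The eigenvalue equation at $x+e_1$ gives a site $y$ with $y_1-x_1\in\{1,2\}$ and
$$|\psi(y)|\ge|\psi(x)|/(4d+2b)\ge\Gamma^{-d-3}|\psi(x)|.$$
Start at a maximum point of $|\psi|$ and take $K=n(2nhw+1)\le3r^{5d+12}$ such steps. Since $2K<L$, the $K+1$ sites visited have distinct first coordinates. The sites outside $A_{nh}$ have at most $K$ different first coordinates, so one visited site lies in $A_{nh}$. Therefore
$$|\psi|_{nh}^2\ge L^{-d}\Gamma^{-2(d+3)K}\ge\Gamma^{-r^{20d}}\ge\varepsilon_L.$$

*Step 3: choice of the cluster.* For $l\le m$ put $a_l(j)=\max_{i\le l}|\psi_i|_j$. By (3.1), $a_l(j+1)\le\theta a_l(j)$. For $0\le j\le nh$ define
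$$k(j)=\max\{l\le m:\ \eta_l\le a_l(j)^2\}.$$
By Steps 1 and 2, $k_0\le k(j)\le n$. Also $k(j)$ is nonincreasing in $j$. Two consecutive numbers among $k(0),k(h),\dots,k(nh)$ must coincide. Hence $k(j)$ has a constant value $k$ on some $[j_0,j_0+h]$.

Let $j_0<j<j_0+h$. Then $0<a\le\theta^j\le\theta$, and $k(j+1)=k$ gives (3.2). If $k<i\le m$, then $k(j-1)=k$ gives
$$\eta_i>a_i(j-1)^2\ge\max(\theta^{-2}a^2,|\psi_i|_{j-1}^2).$$
If $i>m$, then $\eta_i>1/M$, while the maximum in (3.3) is at most $1$. This proves (3.3). ∎

Fix such an assignment. Call $(k,j_0)$ the *type* of $V$, and let $P$ be the orthogonal projection onto $\operatorname{span}(\psi_1,\dots,\psi_k)$. Objects belonging to a second potential $V'$ carry primes.

### 3.2 Comparing two potentials

Call $V,V'\in\mathcal B$ *$j$-linked* if they have the same type $(k,j_0)$ with $j_0<j<j_0+h$, they agree outside $A_j$, and $\|PP'\|\ge1/M$.

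For such a pair and $i,l\le k$, put
$$O_{il}=\langle\psi_i,\psi_l'\rangle,\qquad f_l=(V-V')\psi_l'=(H-\lambda_l')\psi_l',\qquad\phi_l=(1-P)\psi_l'.$$
The vector $f_l$ is supported in $A_j$, and $\|f_l\|\lesssim a'$. We also have
$$(\lambda_i-\lambda_l')\,O_{il}=\langle\psi_i,(V-V')\psi_l'\rangle.\tag{3.4}$$

**Lemma 3.3.** If $V,V'$ are $j$-linked, then $a\approx a'$, $\|P-P'\|\lesssim\theta$, and all singular values of $O$ are at least $1/2$. Moreover,
$$|\phi_l|_{j-1}\lesssim\|f_l\|,\tag{3.5}$$
$$\max_{i\le k}|\psi_i(y)|\lesssim\max_{l\le k}\big(|\psi_l'(y)|+|\phi_l(y)|\big)\qquad\text{for every }y.\tag{3.6}$$

*Proof.* Suppose first that $a'\le a$. Some entry of $O$ has modulus at least $1/(kM)$, and the right side of (3.4) is $\lesssim aa'$ in modulus. Together with (3.2), this gives $|\lambda_l'-E|\lesssim a^2$ for all $l\le k$.

By (3.3), it follows that $|\lambda_i-\lambda_l'|\ge\frac12|\lambda_i-E|$ for $i>k$. We expand
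$$\phi_l=\sum_{i>k}\frac{\langle\psi_i,f_l\rangle}{\lambda_i-\lambda_l'}\,\psi_i,\qquad|\langle\psi_i,f_l\rangle|\lesssim|\psi_i|_{j-1}\|f_l\|.$$
The bound $|\lambda_i-E|\ge M^{-1}|\psi_i|_{j-1}^2$ now gives (3.5).

The geometric mean of the two bounds in (3.3) is $|\lambda_i-E|\ge M^{-1}\theta^{-1}a\,|\psi_i|_{j-1}$. It gives
$$\|\phi_l\|\lesssim\theta\|f_l\|/a\lesssim\theta.$$
Thus $\|(1-P)P'\|\lesssim\theta$. The projections have equal rank, so $\|P-P'\|\lesssim\theta$, and $O^{T}O$ is close to the identity.

Consequently each $\psi_i$ with $i\le k$ is a linear combination of the vectors $P\psi_l'=\psi_l'-\phi_l$, with coefficients bounded by $2$. This proves (3.6). Maximizing (3.6) over $A_j$ and using (3.5) gives $a\lesssim a'$.

By symmetry, $a\approx a'$ for every linked pair. The argument above needs only $a'\lesssim a$, so all its conclusions hold in either order. ∎

### 3.3 Each shell excludes some configurations

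**Lemma 3.4.** Let $\mathcal C\subset\mathcal B$ be a nonempty family of pairwise $j$-linked potentials, and let $Y_j=A_j\setminus A_{j+1}$. There is a set $X\subset Y_j$ with $|X|\le(2w+1)^d$ and the following property. For every $V\in\mathcal C$ there is $x\in X$ such that no $V'\in\mathcal C$ satisfies
$$\{y\in Y_j:V_y\ne V_y'\}=\{x\}.$$

*Proof.* *Step 1: a small set that contains an influential site for every member of $\mathcal C$.* Fix one $V\in\mathcal C$ and a site $x_0\in A_j$ with $\max_{i\le k}|\psi_i(x_0)|=a$. Put $X=B_w(x_0)\cap Y_j$.

Let $V'\in\mathcal C$ be arbitrary. Let $\beta$ be the maximum of $|\psi_l'(y)|$ over $l\le k$ and $y\in B_w(x_0)\cap A_j$. We have
$$(H-\lambda_l')\phi_l=f_l-Pf_l.$$
Here $|f_l|\lesssim\beta$ on $B_w(x_0)$, and $\|Pf_l\|\lesssim aa'\le\theta a$. So (3.1) and (3.5) give $|\phi_l(x_0)|\lesssim\beta+\theta a$.

By (3.6) at $x_0$, we get $a\lesssim\beta+\theta a$. Hence $a'\approx a\lesssim\beta$. By (3.2), the maximum $\beta$ cannot be attained in $A_{j+1}$. Dropping the primes, we have shown that every $V\in\mathcal C$ has a site $x\in X$ with
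$$a\lesssim\max_{i\le k}|\psi_i(x)|.\tag{3.7}$$

*Step 2: the potential at this site cannot be changed.* Let $V$ and $x$ satisfy (3.7). Suppose that $V'\in\mathcal C$ differs from $V$ on $Y_j$ exactly at $x$. Then $V-V'$ is supported in $\{x\}\cup A_{j+1}$, and $|V_x-V_x'|\ge1/\Gamma$.

Put $v=(\psi_i(x))_{i\le k}$ and $v'=(\psi_l'(x))_{l\le k}$. By (3.2), (3.4) and $a\approx a'$,
$$\big\|(E-E')\,O-(V_x-V_x')\,v\,v'^{\,T}\big\|\lesssim\theta^2a^2.\tag{3.8}$$

In case (I), $E=E'$. In case (II) we have $k\ge2$, so we can apply (3.8) to a unit vector orthogonal to $v'$. Since the singular values of $O$ are at least $1/2$, this gives $|E-E'|\lesssim\theta^2a^2$.

In both cases, (3.8) now yields $\|v\|\,\|v'\|\lesssim\theta^2a^2$. By (3.7), $\|v'\|\lesssim\theta^2a$. Therefore
$$\|f_l\|\lesssim\|v'\|+|\psi_l'|_{j+1}\lesssim\theta a.$$
Then (3.5) and (3.6) give $\|v\|\lesssim\theta a$, which contradicts (3.7). ∎

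### 3.4 Proof of Proposition 3.1

Fix one of the at most $n^2$ types $(k,j_0)$, and condition on the potential outside $A_{j_0+1}$. Consider the elements of $\mathcal B$ with these data.

On this set, $\|PP'\|\ge1/M$ is an equivalence relation, because by Lemma 3.3 it forces $\|P-P'\|\lesssim\theta$. There are at most $L^d$ classes. Otherwise we would have $L^d+1$ unit vectors in $\mathbb R^{T_L}$ whose pairwise inner products are less than $1/M$ in modulus, and their Gram matrix would be invertible.

Fix a class $\mathcal K$, and reveal the shells $Y_j$, $j_0<j<j_0+h$, in order. Suppose the potential revealed outside $A_j$ extends to a member of $\mathcal K$. The members that extend it form a pairwise $j$-linked family. Let $\mathcal S$ be the set of their restrictions to $Y_j$, and let $s=(2w+1)^d$.

Lemma 3.4 gives a map from $\mathcal S$ to its complement that switches the value at one site of $X$. This map is at most $s$-to-one, and a switch multiplies the probability of a configuration by at least $q$. Hence
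$$1-\mathbb P(\mathcal S)\ge\frac qs\,\mathbb P(\mathcal S),\qquad\text{that is,}\qquad\mathbb P(\mathcal S)\le(1+q/s)^{-1}.$$

The shells are independent, so $\mathcal K$ has conditional probability at most $(1+q/s)^{-(h-1)}$. Since $h/s\ge3^{-d}r^3$, we conclude that
$$\mathbb P(\mathcal B)\le n^2L^d(1+q/s)^{-(h-1)}\le\exp(-r^{5/2}).$$
This bound is uniform in $(U_x)$, and the proposition follows. ∎

## 4. Multiscale analysis and proof of Theorem 3

The induction follows the scheme of [FS, vDK].

**Proposition 4.1.** Let $(r,L)$ be admissible, and suppose $\pi(r,E_0)\le r^{-p}$. With probability at least $1-e^{-r^2}$, the torus $T_L$ has at most $n$ sites that are $(r,E_0)$-singular, and neither (I) nor (II) holds. Moreover,
$$\pi(r^\alpha,E)\le e^{-r^2}\le(r^\alpha)^{-p}\qquad\text{for }|E-E_0|\le\Gamma^{-r^\alpha-2}.\tag{4.1}$$

*Proof.* By independence, the probability that there are $r^2$ singular sites at mutual distances greater than $2r$ is at most
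$$(L^dr^{-p})^{r^2}\le r^{-r^2}.\tag{4.2}$$
Otherwise all singular sites lie in a union $D$ of $r^2$ balls of radius $2r$, and $|D|\le n$. There are at most $L^{dr^2}$ such unions. By Proposition 3.1, the total probability of failure is at most
$$r^{-r^2}+2L^{dr^2}\exp(-r^{5/2})\le e^{-r^2}.$$

Now take $R=r^\alpha$ and $L=2R+1$. On the event just obtained, Lemma 2.1 shows that the two coefficients in (2.3), at energy $E_0$, are at most $\Gamma^R$ and $\Gamma^{-2}$. Replacing $E_0$ by $E$ adds at most $\Gamma^{-2}$ to the second coefficient. So the origin is $(R,E)$-regular. ∎

**Corollary 4.2.** An energy $E$ belongs to $\Xi$ if and only if $\pi(r,E)\le r^{-p}$ for some $r\ge r_0$. The set $\Xi$ is open. For compact $J\subset\Xi$ and all large $r$,
$$\sup_{E\in J}\pi(r,E)\le\exp(-r^{1/\alpha^2}).\tag{4.3}$$

*Proof.* If $L$ is large and $T_L$ is good at $E$, then (2.3) shows that the origin is $(R,E)$-regular. So every $E\in\Xi$ satisfies the criterion.

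Conversely, suppose the criterion holds at $E$, and put $r_k=r^{\alpha^k}$. Iterating (4.1) gives $\pi(r_{k+1},E')\le e^{-r_k^2}$ for all $k$ and all $E'$ in a fixed neighbourhood of $E$. Monotonicity in $r$ gives (4.3) on that neighbourhood.

For large $L$, apply Proposition 4.1 and Lemma 2.1 with $r=\lfloor L^{1/\alpha}\rfloor$. They show that $T_L$ is good at $E'$ with probability at least $1-e^{-r^2}$. Hence the neighbourhood lies in $\Xi$. Compactness gives (4.3) for $J$. ∎

*Proof of Theorem 3(a).* Let $v_-=\min\operatorname{supp}\mu$, $E_-=v_--2d$ and $s=\lceil L^{1/4}\rceil$. With probability at least $1-L^d\varpi^s$, every segment $\{y,y+e_1,\dots,y+(s-1)e_1\}$ in $T_L$ contains a site $y'$ with $V_{y'}\ge c>v_-$. Then
$$|u(y)|^2\le2|u(y')|^2+2s\sum_{i=0}^{s-2}|u(y+(i+1)e_1)-u(y+ie_1)|^2.$$
Summing over $y$ gives $\|u\|^2\le Cs^2\langle u,(H_L-E_-)u\rangle$. So $\operatorname{dist}(E_-,\sigma(H_L))\ge g:=c'L^{-1/2}$.

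The Combes–Thomas estimate [Ki] then gives $|(H_L-E_-)^{-1}(0,y)|\le2g^{-1}e^{-c''g|y|}$ with $c''=c''(d)>0$. Hence $T_L$ is good for large $L$, and $E_-\in\Xi$.

For the upper edge, take $L$ even and conjugate by $(-1)^{x_1+\dots+x_d}$. This turns $-H_L$ into the operator with potential $-V$. ∎

*Proof of Theorem 3(b).* If all atoms have mass at most $1/4$, we can choose $c$ with $\varpi\in[1/3,2/3]$ and take $q=1/3$. Then $r_0$ depends only on $d$.

For the potential $\kappa V$ with $\kappa$ large, we have $\Gamma=\sqrt{\kappa b}$. If $|\kappa V_0-E|\ge2d\Gamma$, the formula for $(H-E)u(0)$ shows that the origin is $(r_0,E)$-regular. Therefore
$$\sup_E\pi(r_0,E)\le\sup_{v}\mu\big([v-2d\sqrt{b/\kappa},\,v+2d\sqrt{b/\kappa}\,]\big).$$
As $\kappa\to\infty$, the right side tends to the mass of the largest atom. Take $c_d=\min(1/4,r_0^{-p}/2)$ and apply Corollary 4.2. ∎

## 5. Proof of Theorem 2

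Fix compact intervals $J\subset J^+\subset\Xi$, with $J$ in the interior of $J^+$. From now on, "large" and "small" may depend on $d,\mu,J$. The exponent $\zeta=\zeta(d)\in(0,1)$ may decrease finitely many times.

For large $L$ take $r=\lfloor L^{1/\alpha}\rfloor$. Proposition 4.1 gives
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H_L))\le\varepsilon_L\big)\le e^{-L^\zeta}\qquad(E\in J^+).\tag{5.1}$$

Apply the proposition also at each point of a $1/M$-net of $J^+$, which has $O(\Gamma^{2r})$ points. Together with Lemma 2.1 and (2.3), this shows that the following statements hold outside an event of probability $e^{-L^\zeta}$.

- **(S)** No eigenvalue of $H_L$ in $J^+$ is within $\varepsilon_L$ of another eigenvalue.
- **(R)** If $L=2R+1$, the origin is $(R,E)$-regular for every $E\in J$ with $\operatorname{dist}(E,\sigma(H_L))>\varepsilon_L$.

By the *periodic operator on a cube* we mean the torus operator formed from the potential in that cube. The next lemma is the two-box argument of [vDK].

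**Lemma 5.1.** Let $\ell=2R+1$ be large. Let $W$ be a finite subset of $\mathbb Z^d$, or of a torus of side at least $\ell$. Outside an event of probability $|W|^2e^{-\ell^\zeta}$, the following holds. Whenever $E,E'\in J$ satisfy $|E-E'|\le\varepsilon_\ell$, the site $x\in W$ is $(R,E)$-singular and the site $y\in W$ is $(R,E')$-singular, we have $|x-y|\le2R$.

*Proof.* If $|x-y|>2R$, the periodic operators on $B_R(x)$ and $B_R(y)$ are independent. Suppose (R) holds for both and that both sites are singular. Then the first operator has an eigenvalue $\lambda$ within $\varepsilon_\ell$ of $J$ and within $3\varepsilon_\ell$ of the spectrum of the second.

Condition on the first operator, and apply (5.1) at $\lambda$ and $\lambda\pm2\varepsilon_\ell$. Sum over the at most $\ell^d$ choices of $\lambda$ and over $x,y$. ∎

*Proof of (a).* Let $r=\lfloor|\log\delta|/(2\log\Gamma)\rfloor$, so that $\delta\le\Gamma^{-2r}$. Let $Z$ be the set of sites within distance $r^2$ of an $(r,E)$-singular site.

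Suppose $u$ lies in the spectral subspace of $[E-\delta,E+\delta]$ and vanishes on $Z$. Apply (2.2) with $t=r$ at all sites outside $Z$, and take $\ell^2$ norms:
$$\|u\|\le(2r^2+1)^{d/2}(2\Gamma^r\delta+\Gamma^{-r/2})\|u\|.$$
This forces $u=0$. So the subspace has dimension at most $|Z|$, and $\mathbb E|Z|\le L^d(2r^2+1)^d\pi(r,E)$. Now use (4.3). Letting $L\to\infty$ gives the bound on $N$. ∎

*Proof of (b).* Let $\ell=2R+1$ be the largest odd integer not exceeding $|\log\delta|^{1/3}$. Then $\delta\le e^{-\ell^3}$ and $L\ge\ell^6$. Work on the event of Lemma 5.1 with $W=T_L$.

Let $\psi,\psi'$ be orthonormal eigenvectors with eigenvalues $\lambda,\lambda'\in J$ and $|\lambda-\lambda'|\le\delta$. A maximum point $x$ of $|\psi|$ is $(R,\lambda)$-singular. So all sites outside $B_{2R}(x)$ are regular at both energies. Applying (2.2) with $t=\lfloor(|y-x|-\ell)/R\rfloor$ gives
$$|\psi(y)|,\ |\psi'(y)|\le8\cdot4^{-|y-x|/\ell}\qquad(|y-x|\ge\ell).$$

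Let $\widetilde H$ be the periodic operator on $B_{\ell^4}(x)$, a cube of side $\ell'=2\ell^4+1$. The restrictions of $\psi,\psi'$ to $B_{\ell^4-1}(x)$ span a two-dimensional space on which $\|(\widetilde H-\lambda)u\|\le4e^{-\ell^3}\|u\|$. Hence $\widetilde H$ has two eigenvalues within $4e^{-\ell^3}$ of $\lambda$. Since $8e^{-\ell^3}\le\varepsilon_{\ell'}$, statement (S) fails for $\widetilde H$.

Summing over $x$, the total probability is at most $(L^{2d}+L^d)e^{-\ell^\zeta}$. Decreasing $\zeta$ gives (b). ∎

*Proof of (c).* By Borel–Cantelli, the following holds almost surely. For each integer $m\ge3$ and all large $\ell=2R+1$, the conclusion of Lemma 5.1 holds with $W=B_{3\ell^m}(0)$, and (S) holds for the periodic operator on $B_R(0)$.

Let $u$ be a polynomially bounded solution of $Hu=Eu$, with $E\in J$ and $u(x_0)\ne0$. For large $\ell$, the ball $B_{\ell R}(x_0)$ contains an $(R,E)$-singular site, since otherwise (2.2) would give $|u(x_0)|\le2^{-\ell}\ell^{C}$. Thus all singular sites of $W$ lie in $B_{\ell^2}(0)$.

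For $\ell^m\le|y|\le2\ell^m$, inequality (2.2) with $t=\ell^{m-1}$ now gives $|u(y)|\le2^{-\ell^{m-1}}\ell^{C}$. As $m$ is arbitrary, $u(y)=O(e^{-|y|^\beta})$ for every $\beta<1$. Almost every energy with respect to the spectral measure has a nonzero polynomially bounded solution [Ki]. So the spectrum in $J$ is pure point.

For simplicity we argue as in [KM]. Suppose two orthonormal eigenfunctions have the same eigenvalue $E\in J$. Restricting them to $B_{R-1}(0)$ shows that the periodic operator on $B_R(0)$ has two eigenvalues within $e^{-\ell^{2/3}}$ of $E$, for all large $\ell$. This contradicts (S).

Finally, $\Xi$ is a countable union of compact intervals. ∎

## 6. Proof of Theorem 1

We approximate by independent blocks, as in [Mo, Mi, CGK]. In place of Minami's estimate we use Theorem 2(b), averaged over the unfolded energy.

### 6.1 Locality

**Lemma 6.1.** Let $\rho$ be a large integer. Let each of $H',H''$ be the Anderson operator on $\mathbb Z^d$ or on a torus of side at least $2\rho+1$, coupled so that their potentials agree on $B_\rho(x)$. If $f$ is continuous and supported in $J$, then
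$$\mathbb E\big|f(H')(x,x)-f(H'')(x,x)\big|\le2\sup_{|E-E'|\le e^{-\rho^\zeta}}|f(E)-f(E')|+\|f\|_\infty e^{-\rho^\zeta}.$$

*Proof.* Take $r=\lfloor\rho^{1/\alpha}\rfloor$, $\eta=1/M=\Gamma^{-2r}$, and $z=E+i\eta$ with $E\in J$. The resolvents $G',G''$ at $z$ have norm at most $M$.

As in (4.2), outside an event of probability $r^{-r^2}$ the ball $B_{\rho/4}(x)$ contains at most $n$ sites that are $(r,E)$-singular. In that case apply Lemma 2.1 to $H'$ with $L=\rho$. The resulting $u$ satisfies $H''u=H'u$, so $|G'(x,x)-G''(x,x)|\le M\Gamma^{-2\rho^{3/4}}$. Hence
$$\mathbb E|G'(x,x)-G''(x,x)|\le M\Gamma^{-2\rho^{3/4}}+2Mr^{-r^2}\le e^{-r^2}.$$

Let $f_\eta$ be the convolution of $f$ with the Poisson kernel of width $\eta$. Then $f_\eta(H')(x,x)=\frac1\pi\int f(E)\operatorname{Im}G'(x,x)\,dE$, and likewise for $H''$. So the expected difference for $f_\eta$ is at most $|J|\,\|f\|_\infty e^{-r^2}$. Finally,
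$$\|f-f_\eta\|_\infty\le\sup_{|E-E'|\le\sqrt\eta}|f(E)-f(E')|+2\sqrt\eta\,\|f\|_\infty.$$
This proves the lemma for any $\zeta\le1/(2\alpha)$. ∎

### 6.2 Independent blocks

Now fix $\zeta$ such that Theorem 2 and Lemma 6.1 hold. Write $J=[E_1,E_2]$, and let $N(E_1)<\tau<N(E_2)$. For $2^m\le L<2^{m+1}$ set
$$\rho=\lceil m^{2/\zeta^2}\rceil,\qquad\ell=\rho^2.$$

Let $\varphi\ge0$ be Lipschitz with compact support on $(\mathbb R/\mathbb Z)^d\times\mathbb R$, and put
$$f_y(E)=\varphi\big(y,L^d(N(E)-\tau)\big).$$
For large $L$, the function $f_y$ is supported in $J$. By Theorem 2(a), the error in Lemma 6.1 for $f_y$ is at most $CL^de^{-m^2}=o(L^{-d})$, uniformly in $y$.

Since $N$ is continuous, it pushes $dN$ forward to Lebesgue measure on $[0,1]$. Comparing with the operator on $\mathbb Z^d$, we get for $H'\in\{H_L,H_\ell\}$ and every site $x$
$$\mathbb Ef_y(H')(x,x)=L^{-d}\Big(\int\varphi(y,s)\,ds+o(1)\Big).\tag{6.1}$$

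Place $\lfloor L/\ell\rfloor^d$ disjoint cubes $Q$ of side $\ell$ in $T_L$. Let $H_Q$ be the periodic operator on $Q$, and let $y_Q$ be a point of $Q/L$. The variables $Z_Q=\operatorname{tr}f_{y_Q}(H_Q)$ are independent. We claim that
$$\mathbb E\Big|\xi_{L,\tau}(\varphi)-\sum_QZ_Q\Big|\longrightarrow0.\tag{6.2}$$

To see this, write $\xi_{L,\tau}(\varphi)=\sum_xf_{x/L}(H_L)(x,x)$, and consider first a site with $B_\rho(x)\subset Q$. Replacing $x/L$ by $y_Q$ costs $O(\ell L^{-d-1})$ in expectation, by (6.1) applied to a fixed cutoff function. Replacing $H_L$ by $H_Q$ costs $o(L^{-d})$, by Lemma 6.1.

There are $O((\rho/\ell+\ell/L)L^d)=o(L^d)$ other sites. By (6.1), each contributes $O(L^{-d})$ in expectation to either sum. This proves (6.2).

### 6.3 A block rarely contributes two eigenvalues

Define the interval
$$I_m(\tau)=\{E\in J:\ |N(E)-\tau|\le m2^{-md}\},$$
and let $K_m(\tau)$ be the number of eigenvalues of $H_\ell$ in it. Recall that $\ell$ depends only on $m$ and grows polynomially in $m$.

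**Lemma 6.2.** For Lebesgue-almost every $\tau$, we have $2^{md}\,\mathbb P(K_m(\tau)\ge2)\to0$.

*Proof.* By Fubini, $\int|I_m(\tau)|\,d\tau\le2m2^{-md}|J|$. So $\sum_m2^{m/2}|I_m(\tau)|$ is finite for almost every $\tau$. For such $\tau$ we have $|I_m(\tau)|\le2^{-m/2}$ for all large $m$.

Let $\mathcal E_m$ be the event that $H_\ell$ has two eigenvalues in $J$ at distance at most $2^{-m/2}$. Theorem 2(b) applies because $\ell\ge m^2$. Using Fubini again, for large $m$,
$$\int2^{md}\,\mathbb E[\mathbf 1_{\mathcal E_m}K_m(\tau)]\,d\tau\le2m\,\ell^d\,\mathbb P(\mathcal E_m)\le2m\,\ell^{3d}e^{-(m/3)^\zeta}.$$
The right side is summable in $m$, so the integrand tends to zero for almost every $\tau$.

Once $|I_m(\tau)|\le2^{-m/2}$, we have $\mathbf 1_{\{K_m(\tau)\ge2\}}\le\mathbf 1_{\mathcal E_m}K_m(\tau)$. The lemma follows. ∎

### 6.4 Conclusion

*Proof of Theorem 1(a).* Take $\tau$ as in Lemma 6.2. For large $L$, every $f_y$ vanishes outside $I_m(\tau)$. The quantities
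$$1-e^{-Z_Q}\qquad\text{and}\qquad\operatorname{tr}\,(1-e^{-f_{y_Q}})(H_Q)$$
both lie in $[0,\ell^d]$. They are equal unless $H_Q$ has two eigenvalues in $I_m(\tau)$. So Lemma 6.2, and (6.1) applied to $1-e^{-\varphi}$, give
$$\mathbb E(1-e^{-Z_Q})=(\ell/L)^d\Big(\int(1-e^{-\varphi(y_Q,s)})\,ds+o(1)\Big)$$
uniformly in $Q$. By independence and (6.2),
$$\mathbb Ee^{-\xi_{L,\tau}(\varphi)}=\prod_Q\mathbb Ee^{-Z_Q}+o(1)\longrightarrow\exp\Big(-\iint(1-e^{-\varphi})\,dy\,ds\Big).\tag{6.3}$$

Approximation from above and below extends (6.3) to all continuous $\varphi\ge0$ with compact support. The limit is the Laplace functional of the Poisson process, and convergence of these functionals is equivalent to convergence in distribution [Ka].

The preimage under $N$ of a Lebesgue-null set is $dN$-null. Exhausting $\Xi$ by countably many intervals $J$ proves (a). ∎

*Proof of (b).* A $dN$-null set meets $\{N'>0\}$ in a Lebesgue-null set. If $N'(E)\in(0,\infty)$, the monotone maps $s\mapsto L^d(N(E+sL^{-d})-N(E))$ converge locally uniformly to $s\mapsto N'(E)s$. So (b) follows from (a). ∎

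*Proof of (c).* Let $\nu=N(E_2)-N(E_1)$; we may assume $\nu>0$. Take $\varphi$ depending only on $s$, and set
$$\Phi_L=\int_{N(J)}e^{-\xi_{L,\tau}(\varphi)}\,d\tau,\qquad\widetilde\Phi_L=\int_{N(J)}e^{-\sum_QZ_Q}\,d\tau.$$
By (6.2), (6.3) and dominated convergence, $\mathbb E|\Phi_L-\widetilde\Phi_L|\to0$ and
$$\mathbb E\Phi_L\to\nu\exp\Big(-\int(1-e^{-\varphi})\,ds\Big).$$

Resampling the potential in one cube changes $\widetilde\Phi_L$ by at most $C(\ell/L)^d$. The Efron–Stein inequality therefore gives $\operatorname{Var}\widetilde\Phi_L\le C(\ell/L)^d$. So $\Phi_L$ converges in probability to the limit above.

Let $\Psi_L(s)$ be the measure of the set of $\tau\in N(J)$ for which no number $L^d(N(\lambda_i)-\tau)$ lies in $(0,s)$. If $\varphi$ is supported in $(0,s)$, then $\Psi_L(s)\le\Phi_L$. If $\varphi\ge A$ on $[0,s]$, then $\Psi_L(s)\ge\Phi_L-e^{-A}$. Optimizing over $\varphi$ and $A$ gives $\Psi_L(s)\to\nu e^{-s}$ in probability.

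The points $L^dN(\lambda_i)$ cut the interval $L^dN(J)$ into pieces of lengths $g_i$, and
$$\Psi_L(s)=L^{-d}\sum_i(g_i-s)_++O(sL^{-d}).$$
The sum is convex in $s$, so its right derivative lies between its left and right difference quotients. It follows that $L^{-d}\#\{i:g_i>s\}\to\nu e^{-s}$ in probability. Apart from the two end pieces, this is the count in (c). ∎
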